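\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newcommand{\CC}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tors}{\mathrm{tors}}

\begin{document}
\begin{abstract}
A hyperelliptic curve $\CC$ of genus $g>1$ in characteristic zero, embedded in its jacobian by means of a Weierstrass point, contains finitely many torsion points. Among them are the $2g+2$ Weierstrass points. Bekker and Zarhin showed that infinitely many such curves have four points of order $2g+1$, while only finitely many have six.

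We treat torsion points of all orders at once. If $\CC$ has more than $\max(16,2g+6)$ torsion points, then it is defined over a number field and its height is bounded in terms of $g$. So, for a given $g$, only finitely many such curves are defined over number fields of bounded degree. For $g\ge5$, only finitely many of them have a simple jacobian, and the constant $2g+6$ is best possible in all these statements.
\end{abstract}

\title[Torsion points of arbitrary order]{Torsion points of arbitrary order on hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\CC$ be a hyperelliptic curve of genus $g>1$ over an algebraically closed field $K$ of characteristic zero, with jacobian $J$ and hyperelliptic involution $\iota$. We choose a Weierstrass point $\OO$ and embed $\CC$ in $J$ by $P\mapsto (P)-(\OO)$, so that $\iota(P)=-P$. The Weierstrass points are killed by $2$. Hence the set $\CC_\tors$ of torsion points of $J$ lying on $\CC$ does not depend on $\OO$. It is finite by Raynaud's theorem \cite{Raynaud}, and it consists of the $2g+2$ Weierstrass points and a certain number of pairs $P,\iota(P)$. The following is known about its size.

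\begin{itemize}
\item[(i)] On the generic hyperelliptic curve there are no such pairs (Poonen and Stoll \cite[Th.~7.1]{PS}).
\item[(ii)] The number of torsion points on any curve is bounded in terms of the genus. Dimitrov, Gao and Habegger \cite{DGH} proved this for curves of large height and for curves over number fields of bounded degree, and K\"uhne \cite{Kuhne} proved it in general. See \cite{DKY} for an earlier special case and \cite{YYZ} for an explicit bound.
\item[(iii)] A non-isotrivial curve over a function field has at most $16g^2+32g+124$ torsion points (Looper, Silberman and Wilms \cite{LSW}).
\item[(iv)] For a given $g$, infinitely many pairs $(\CC,\OO)$ have four points of order $2g+1$. Only finitely many have six, and these are defined over number fields (Bekker and Zarhin \cite{BZ20,BZ21}; for $g=2$ see also \cite{BGL}).
\end{itemize}

The proof of (iv) rests on the factorization of $(x+1)^{2g+1}-x^{2g+1}$ and is specific to the order $2g+1$. We show that for $g\ge 5$ the threshold between four and six points is the same for torsion points of arbitrary, possibly different, orders. For the Weierstrass embedding of a hyperelliptic curve in characteristic zero, this gives the exact constant in (iii) and in the large height case of (ii).

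Put
$$k(g):=\max(3,\,8-g).$$
We call $\CC$ {\sl exceptional} if it has at least $k(g)$ pairs of non-Weierstrass torsion points or, equivalently, if
$$\#(\CC_\tors)>\max(16,\,2g+6).$$
For $g\ge5$ this means that $\CC$ has at least six non-Weierstrass torsion points. Curves are counted up to isomorphism over $K$. The {\sl branch points} of $\CC$ are those of the double cover $x\colon\CC\to\PP^1$.

\begin{thm}\label{rigid}
Let $g>1$.
\begin{enumerate}
\item[(1)] Every exceptional curve of genus $g$ is defined over a number field.
\item[(2)] For each $N\ge1$, only finitely many pairs $(\CC,\OO)$ of genus $g$ have at least $2k(g)$ non-Weierstrass points of order dividing $N$.
\end{enumerate}
\end{thm}

\begin{thm}\label{height}
Let $g>1$. The cross-ratios of the branch points of the exceptional curves of genus $g$ have bounded absolute Weil height. Consequently, for each $D$, only finitely many exceptional curves of genus $g$ can be defined over number fields of degree at most $D$.
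\end{thm}

\begin{thm}\label{simple}
Let $g\ge5$. Only finitely many hyperelliptic curves of genus $g$ over $K$ have a simple jacobian and more than $2g+6$ torsion points.
\end{thm}

For $g\ge5$ none of these theorems holds with a smaller constant than $2g+6$, as the next statement shows.

\begin{prop}\label{sharp}
Let $g>1$. Hyperelliptic curves of genus $g$ with $\End(J)=\ZZ$ and $\#(\CC_\tors)\ge 2g+6$ include infinitely many curves defined over $\QQ$, and also complex curves not defined over any number field.
\end{prop}

\begin{Rem}
The set of all exceptional curves of a given genus may be infinite. Poonen \cite{Poonen} found infinitely many curves of genus $2$ with at least $22$ torsion points, and there is one with $34$ \cite{FS}. By Theorem \ref{height}, however, only finitely many curves of genus $2$ over a given number field have more than $16$. Remark \ref{genus5} below shows that simplicity cannot be omitted from Theorem \ref{simple} when $g=5$.
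\end{Rem}

\begin{Rem}
We do not know whether simplicity can be omitted for $g\ge6$, or whether $16$ is optimal for $g\le4$. We give no explicit bounds in Theorems \ref{height} and \ref{simple}.
\end{Rem}

The proof of Theorem \ref{rigid} is elementary. Each torsion point $P_i$ gives a function $u_i$ with divisor supported on $P_i,\iota(P_i)$. Consider a family of curves with three or more pairs of torsion points. If all values $u_i(P_j)$ are constant, then the family is constant; this is a logarithmic version of Pirola's argument \cite{Pirola} for the rigidity of hyperelliptic curves in abelian varieties. Otherwise some $u_i(P_j)$ has a pole. We show that at this pole the branch points collide in pairs and that their limits lie on several circles at once. Plane geometry then gives the bound $16$. Theorems \ref{height} and \ref{simple} combine Theorem \ref{rigid} with the relative Manin--Mumford theorem of Gao and Habegger \cite{GH}.

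Section \ref{sec2} collects auxiliary facts, and Section \ref{sec3} studies the functions $u_i$. Theorems \ref{rigid} and \ref{height} are proved in Section \ref{sec4}, Theorem \ref{simple} in Section \ref{sec5}, and Proposition \ref{sharp} in Section \ref{sec6}.

\section{Preliminaries}\label{sec2}

\subsection*{Circles}
Distinct points $p,q\in\PP^1(\C)$ are {\sl symmetric} with respect to a circle if the circle has center $0$ in a coordinate in which $p=\infty$ and $q=0$. The circle and $p$ determine $q$.

\begin{lem}\label{circles}
Let $X,E\subset\PP^1(\C)$ be finite sets, each with at least three elements. Suppose that for all distinct $p,q\in X$ the set $E\setminus\{p,q\}$ lies on a circle $\Gamma_{pq}$ with respect to which $p$ and $q$ are symmetric. Then $\#(X)+\#(E)\le8$.
\end{lem}

\begin{proof}
If $p,q,r\in X$ are distinct, then $\Gamma_{pq}\neq\Gamma_{pr}$, so $E\setminus\{p,q,r\}$ has at most two elements. Since $\#(E)\ge3$, it follows that $\#(X\setminus E)\le2$. Choosing $\{p,q,r\}$ to contain $X\setminus E$, we get $\#(X\cup E)\le5$.

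Suppose that $\#(X)+\#(E)\ge9$. Then, in a suitable coordinate, $X\cup E=\{z_1,z_2,z_3,z_4,\infty\}$ with all $z_i\in X\cap E$. Let $i,j,l$ be distinct. If $\infty\in E$, then $\Gamma_{z_iz_j}$ is the perpendicular bisector of $z_i,z_j$ and contains $z_l$. If $\infty\in X$, then $\Gamma_{\infty z_l}$ has center $z_l$ and contains $z_i,z_j$. In both cases $z_l$ is equidistant from $z_i$ and $z_j$. So the six distances between $z_1,\dots,z_4$ are equal, which is impossible in the plane.
\end{proof}

\subsection*{Vertices}
Let $\KK=\bigcup_n\C((t^{1/n}))$ be the field of Puiseux series, with its non-archimedean absolute value $|\cdot|$ and valuation ring $\KK^\circ$. It is algebraically closed, its residue field is $\C$, and $|\KK^*|=|t|^{\QQ}$.

A {\sl vertex} $\zeta$ is a coordinate $z$ on $\PP^1_\KK$, taken modulo $\mathrm{PGL}_2(\KK^\circ)$. (These are the points of type 2 of the Berkovich line.) It defines a Gauss norm
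$$\Bigl|\sum c_nz^n\Bigr|_\zeta=\max|c_n|$$
on the function field, with residue field $\C(\bar z)$. It also defines a reduction map $\PP^1(\KK)\to\PP^1(\C)$, unique up to $\mathrm{PGL}_2(\C)$. We call the fibers of this map the {\sl directions} at $\zeta$ and label them by points of $\PP^1(\C)$. If $|h|_\zeta=1$, then the order of the reduction $\bar h$ at $\alpha\in\PP^1(\C)$ is the number of zeros minus the number of poles of $h$ in the direction $\alpha$. This follows by factoring $h$.

For distinct $a,b\in\PP^1(\KK)$, let $(a,b)$ be the set of vertices at which $a$ and $b$ lie in different directions. If $z(a)=\infty$ and $z(b)=0$, these vertices are given by the coordinates $z/c$ with $c\in\KK^*$. Clearly $(a,a')\subset(a,b)\cup(b,a')$. Three distinct points lie in three different directions at exactly one vertex, their {\sl median}. Any two distinct vertices can be given by coordinates $z$ and $z/c$ with $|c|<1$.

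\subsection*{Abelian schemes}
Let $S$ be a smooth irreducible quasi-projective variety over $\Qb$, with a Weil height $h$ coming from a projective embedding. Let $\mathcal A\to S$ be an abelian scheme of relative dimension $a\ge1$, and let $\sigma$ be a section whose multiples are Zariski dense in $\mathcal A$. Let $S_\tors\subset S(\Qb)$ be the set where $\sigma$ is torsion. The {\sl Betti map} sends $s\in S(\C)$, locally, to the $2a$ real coordinates of $\sigma(s)$ in a basis of the period lattice. Let $r\le2\dim S$ be its generic real rank. We use two theorems.

\begin{itemize}
\item[(A)] If $S_\tors$ is Zariski dense in $S$, then $r=2a$ \cite[Th.~1.3]{GH}.
\item[(B)] If $r=2\dim S$, then $h$ is bounded on $S_\tors\cap U$ for some dense Zariski open $U\subset S$. This is the height inequality \cite[Th.~1.6 and Th.~B.1]{DGH} applied to points of N\'eron--Tate height zero.
\end{itemize}

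\section{Hyperelliptic curves}\label{sec3}

In this section $\CC$ is defined over an algebraically closed field $F$ of characteristic zero. We call $u\in F(\CC)$ {\sl normalized} if it is nonconstant, $u\circ\iota=1/u$, and $u=1$ at every Weierstrass point. We put
$$\tr u:=u+1/u\in F(x).$$
The function $u-1/u$ is nonzero and changes sign under $\iota$, and its square is $(\tr u)^2-4$. Hence:
\begin{equation}\label{branch}
\begin{gathered}
\tr u=2\ \text{at every branch point};\\
(\tr u)^2-4\ \text{has odd order exactly at the branch points}.
\end{gathered}
\end{equation}

From now on $P_1,\dots,P_k$ denote non-Weierstrass points with distinct images $x_i=x(P_i)$. A {\sl relation} is a nonzero vector $(a_i)\in\ZZ^k$ such that $\sum a_iP_i$ is torsion in $J$.

\begin{lem}\label{units}
For every relation $(a_i)$ there is a normalized function whose divisor is a positive multiple of $\sum a_i\bigl((\iota P_i)-(P_i)\bigr)$. The poles of its trace are the $x_i$ with $a_i\ne0$.
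\end{lem}

\begin{proof}
A positive multiple of this divisor is the divisor of a function $u$. The product $u\cdot(u\circ\iota)$ is constant, and we scale $u$ to make it $1$. Then $u=\pm1$ at the Weierstrass points, and $u^2$ has the required properties.
\end{proof}

In particular, if $P_i$ is torsion, we obtain a normalized function $u_i$ whose trace
$$\varphi_i:=\tr u_i$$
has $x_i$ as its only pole.

If $u=az^m+\cdots$ and $v=bz^n+\cdots$ in a local parameter $z$ at $Q\in\CC(F)$, with $ab\neq0$, then the tame symbol is $(u,v)_Q=(-1)^{mn}a^n/b^m$.

\begin{prop}\label{descent}
Let $F_0\subset F$ be an algebraically closed subfield. Let $v_1,\dots,v_r$ be normalized functions such that $(v_1,v_j)_Q\in F_0$ for all $j$ and $Q$. Then the traces of all monomials $v_1^{n_1}\cdots v_r^{n_r}$ $(n_j\in\ZZ)$ generate over $F_0$ a field $F_0(\psi)$, where $\psi\in F(x)\setminus F$.
\end{prop}

\begin{proof}
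Put $u=v_1$ and $v=v_j$. Let $\partial$ be a derivation of $F$ over $F_0$. For an extension $D$ of $\partial$ to $F(\CC)$, consider the differential
$$\Omega=\frac{Dv}{v}\,\frac{du}{u}-\frac{Du}{u}\,\frac{dv}{v}$$
on $\CC$. Two extensions differ by an $F(\CC)$-multiple of $d/du$, so $\Omega$ does not depend on $D$. Replacing $D$ by its conjugate under $\iota$, we see that $\iota^*\Omega=\Omega$.

Let $z\in F(\CC)$ be a local parameter at $Q$, and choose $D$ with $Dz=0$. Then $D$ acts on Laurent expansions in $z$ by applying $\partial$ to the coefficients. In the notation above, $Du/u$ and $Dv/v$ are regular at $Q$, with values $\partial a/a$ and $\partial b/b$. So $\Omega$ has at most a simple pole at $Q$, with residue
$$m\frac{\partial b}{b}-n\frac{\partial a}{a}=-\frac{\partial (u,v)_Q}{(u,v)_Q}=0.$$
Thus $\Omega$ is regular. Since $\iota$ acts as $-1$ on regular differentials, $\Omega=0$. Now choose the extension $D$ with $Dv_1=0$. We get $Dv_j=0$ for all $j$, so $D$ kills the field $L$ generated over $F_0$ by the traces.

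It follows that $L$ and $F$ are linearly disjoint over $F_0$. Otherwise, take a shortest linear dependence $\sum c_i\ell_i=0$ with $c_i\in F$, $c_1=1$ and $\ell_i\in L$ linearly independent over $F_0$. Applying $D$ gives a shorter one unless all $\partial c_i=0$. Since $\partial$ is arbitrary, all $c_i$ lie in $F_0$, a contradiction.

The field $L\subset F_0(v_1,\dots,v_r)$ is finitely generated over $F_0$. By L\"uroth's theorem, $LF\subset F(x)$ is a rational function field in one variable over $F$. By linear disjointness, $L$ is the function field of a curve of genus $0$ over $F_0$.
\end{proof}

\begin{cor}\label{constant}
Let $k\ge3$ and let $P_1,\dots,P_k$ be torsion points. If $\varphi_i(x_j)\in F_0$ for all $i\ne j$, then, in a suitable coordinate, the branch points and all $x_i$ lie in $\PP^1(F_0)$.
\end{cor}

\begin{proof}
The values $u_i(P_j)$, $i\neq j$, lie in $F_0$, because they are roots of $T^2-\varphi_i(x_j)T+1$. Up to sign, the tame symbols of the $u_i$ are powers of these values. So Proposition \ref{descent} gives $\varphi_i=R_i(\psi)$ with $R_i\in F_0(T)$. Since $x_i$ is the only pole of $\varphi_i$, the map $\psi\colon\PP^1\to\PP^1$ is totally ramified at $x_i$. If $n=\deg\psi$, the Hurwitz formula gives $3(n-1)\le2n-2$. Hence $n=1$ and $\psi$ is a coordinate. In this coordinate $x_i$ is a pole of $R_i$, and the branch points are zeros of $R_1-2$.
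\end{proof}

\section{Proof of Theorems \ref{rigid} and \ref{height}}\label{sec4}

We first study curves over $\KK$ for which some $\varphi_i(x_j)$ has a pole. Then we deduce Theorem \ref{rigid}, and finally we bound the heights.

\subsection*{Step 1}
Let $\CC$ be defined over $\KK$ and let $P_1,\dots,P_k$ be torsion points. A vertex is {\sl even} if each of its directions contains an even number of branch points.

\begin{lem}\label{even}
Let $i\ne j$, and use coordinates in which $x_i=\infty$ and $x_j=0$.
\begin{itemize}
\item[(i)] If $|\varphi_i(x_j)|>1$, then every $\zeta\in(x_i,x_j)$ is even and satisfies $|\varphi_i|_\zeta>1$.
\item[(ii)] If $|\varphi_i(x_j)|\le1$, then there is $\zeta\in(x_i,x_j)$ at which $|\varphi_i|_\zeta=1$ and $\bar\varphi_i$ is a nonconstant polynomial. This vertex is not even.
\end{itemize}
\end{lem}

\begin{proof}
Write $\varphi_i=\sum c_nx^n$, so that $c_0=\varphi_i(x_j)$. At the vertex given by $x/c$ we have $|\varphi_i|_\zeta=\max|c_nc^n|$. By \eqref{branch}, the number of branch points in a direction $\alpha\neq\infty$ has the same parity as the number of zeros of $\varphi_i^2-4$ there.

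In case (i), $|\varphi_i|_\zeta\ge|c_0|>1$. After scaling, $\varphi_i^2-4$ reduces to the square of a nonzero polynomial. So every direction $\alpha\ne\infty$ contains an even number of branch points. The same holds for $\infty$, since the total is $2g+2$.

In case (ii), choose $c$ with $\max_{n\ge1}|c_nc^n|=1$. Then $\bar\varphi_i$ is a nonconstant polynomial. So $\bar\varphi_i^2-4$ is not a square, and it has a zero of odd order.
\end{proof}

We say that $x_i$ and $x_j$ are {\sl linked} if $|\varphi_i(x_j)|>1$. By Lemma \ref{even} this holds exactly when all vertices of $(x_i,x_j)$ are even. Therefore the relation is symmetric, and two distinct points linked to a third one are linked to each other.

\begin{lem}\label{pairs}
Let $x_1$ and $x_2$ be linked. Let $\zeta\in(x_1,x_2)$ be given by a coordinate $z$ with $z(x_1)=\infty$ and $z(x_2)=0$. Then each direction $\alpha\in\C^*$ contains either no branch points or exactly two. The $\alpha$ of the second kind lie on a circle with center $0$.
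\end{lem}

\begin{proof}
Extend $|\cdot|_\zeta$ to $\KK(\CC)$. For $i=1,2$ choose $c_i\in\KK$ with $|c_i|=|\varphi_i|_\zeta>1$. Replacing $u_i$ by $1/u_i$ if necessary, we may assume that $|u_i|_\zeta>1$. Then $u_i/c_i$ and $\varphi_i/c_i$ have the same reduction. For $i=1$ it is a nonzero polynomial $p_1(\bar z)$, and for $i=2$ it is a nonzero polynomial $p_2(1/\bar z)$.

The polynomials $p_1,p_2$ are not both constant. Otherwise we would have $|\varphi_1(e)|>1$ whenever $|z(e)|\le1$, and $|\varphi_2(e)|>1$ whenever $|z(e)|\ge1$. This is false for a branch point $e$, by \eqref{branch}.

Choose positive integers $a,b$ with $|c_1|^a=|c_2|^b$ and put $w=u_1^a/u_2^b$. Then $|w|_\zeta=1$, and $\bar w$ is a constant multiple of $p_1(\bar z)^a/p_2(1/\bar z)^b$. In particular, $\bar w$ is a nonconstant element of $\C(\bar z)$.

On the other hand, $\tr w\in\KK[z,1/z]$, so $\bar w+1/\bar w$ is a Laurent polynomial. Hence $\bar w$ has no zeros or poles in $\C^*$, that is, $\bar w=\gamma\bar z^n$ with $\gamma\in\C^*$ and $n\ne0$. The Laurent polynomial $\tr w-2$ vanishes at every branch point, and its reduction is
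$$\frac{(\gamma\bar z^n-1)^2}{\gamma\bar z^n}.$$
So a direction $\alpha\in\C^*$ contains at most two branch points, and it contains none unless $\gamma\alpha^n=1$. Since $\zeta$ is even, the lemma follows.
\end{proof}

\begin{lem}\label{third}
If $x_1$ and $x_2$ are linked, then any two of $x_1,\dots,x_k$ are linked.
\end{lem}

\begin{proof}
Suppose that $x_3$, say, is not linked to $x_1$. Choose the coordinate $x$ so that $x_1=0$, $x_2=1$, $x_3=\infty$. By Lemma \ref{pairs}, applied to the median of these points, at most two branch points satisfy $|e|>1$.

Let $\zeta\in(x_3,x_1)$ be the vertex provided by Lemma \ref{even}(ii) for $\varphi_3$. It is given by a coordinate $x/c$. It is not even, so it does not lie in $(x_1,x_2)$, and hence $|c|>1$. Therefore all but at most two branch points lie in the direction $0$ at $\zeta$.

By \eqref{branch}, the polynomial $\bar\varphi_3^2-4$ vanishes to order at least $2g$ at $0$ and has at most two simple zeros. Let $n=\deg\bar\varphi_3$, and let $m_1,m_2,\dots$ be the multiplicities of the zeros of $\bar\varphi_3^2-4$, so that $\sum m_j=2n$. Counting the zeros of the derivative of $\bar\varphi_3$, we get
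$$n-1\ge\sum_j(m_j-1)=n+\sum_j\Bigl(\frac{m_j}2-1\Bigr)\ge n+(g-1)-2\cdot\frac12.$$
This contradicts $g>1$.
\end{proof}

\begin{prop}\label{local}
If $k\ge3$ and $|\varphi_i(x_j)|>1$ for some $i\ne j$, then $g+k\le7$.
\end{prop}

\begin{proof}
By Lemma \ref{third}, any two of the $x_i$ are linked. Let $\zeta$ be the median of three of them. Each direction at $\zeta$ avoids at least two of these three points. By Lemma \ref{pairs} it contains $0$ or $2$ branch points.

At most one vertex has this property. Indeed, if $z$ and $z/c$, $|c|<1$, gave two such vertices, then their directions $\{|z|<1\}$ and $\{|z|>|c|\}$ would cover $\PP^1(\KK)$, and we would have $2g+2\le4$.

So all triples have the same median $\zeta$. Hence $x_1,\dots,x_k$ reduce at $\zeta$ to a set $X$ of $k$ distinct points. The branch points reduce to a set $E$ of $g+1\ge3$ points. By Lemma \ref{pairs}, these sets satisfy the hypothesis of Lemma \ref{circles}. Thus $k+(g+1)\le8$.
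\end{proof}

\subsection*{Step 2}
From now on $k=k(g)$, so that $k\ge3$ and $g+k\ge8$. Let $M$ be the variety over $\QQ$ that parametrizes smooth curves
$$y^2=x(x-1)(x-\lambda_1)\cdots(x-\lambda_{2g-1}),\qquad \OO=\infty,$$
together with $k$ non-Weierstrass points $P_i=(x_i,y_i)$ with distinct $x_i$. Its dimension is $2g-1+k$. Let $M[N]$ be the closed subset where all $NP_i=0$, and put $M_\tors=\bigcup_NM[N]$. Every exceptional curve comes from a point of $M_\tors$.

We claim that $M[N]$ is finite. If not, it contains an irreducible complex curve. Let $F$ be an algebraic closure of its function field. The generic point gives a curve over $F$ with torsion points $P_1,\dots,P_k$ such that not all $\lambda_j,x_i$ lie in $\C$. These are cross-ratios with the branch points $0,1,\infty$. So, by Corollary \ref{constant}, some $s=\varphi_i(x_j)$ does not lie in $\C$. Since $F$ is algebraic over $\C(s)$, there is a $\C$-embedding $F\to\KK$ with $s\mapsto1/t$. This contradicts Proposition \ref{local}.

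The finiteness of $M[N]$ is assertion (2) of Theorem \ref{rigid}. Since $M[N]$ is defined over $\QQ$, its points are algebraic, which proves assertion (1).

\subsection*{Step 3}
Let $h$ be the Weil height of $(\lambda_1,\dots,\lambda_{2g-1})$, viewed as a function on $M(\Qb)$.

\begin{lem}\label{dense}
Let $Z\subset M_{\Qb}$ be an irreducible closed subvariety of dimension $d>0$ in which $M_\tors\cap Z$ is Zariski dense. Let $(\CC,P_1,\dots,P_k)$ be its geometric generic point. Let $A\subset J^k$ be the identity component of the Zariski closure of the group generated by $(P_1,\dots,P_k)$. Then $\dim A=d$, and $h$ is bounded on $M_\tors\cap U$ for some dense open $U\subset Z$.
\end{lem}

\begin{proof}
Put $a=\dim A$. Some positive multiple $\sigma$ of $(P_1,\dots,P_k)$ lies in $A$ and generates a dense subgroup of $A$. Choose a connected finite \'etale cover $S$ of a smooth dense open subset of $Z$, over which $A$ extends to an abelian subscheme of the $k$th power of the relative jacobian, with section $\sigma$.

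For a suitable $N$ the locus $N\sigma=0$ in $S$ is nonempty. It is locally defined by $a$ equations, and it is finite by Step 2. Hence $d\le a$. By (A), the Betti map of $\sigma$ has generic rank $2a$, so $a\le d$. Thus $a=d$ and the rank is $2\dim S$. Now (B) bounds the height on $S$, and therefore $h$, on the torsion points of a dense open subset.
\end{proof}

Suppose that $h$ is unbounded on $M_\tors$. Choose a minimal closed subset $Z\subset M_{\Qb}$ such that $h$ is unbounded on $M_\tors\cap Z$. Then $Z$ satisfies the hypotheses of Lemma \ref{dense}. So $h$ is unbounded on $M_\tors\cap(Z\setminus U)$, contrary to minimality.

All cross-ratios of branch points are fixed rational functions of the $\lambda_j$, so their heights are bounded. If the curve is defined over a number field of degree at most $D$, then the absolute Galois group of that field permutes these cross-ratios. Their degrees are then at most $D(2g+2)^4$. Northcott's theorem completes the proof of Theorem \ref{height}.

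\section{Proof of Theorem \ref{simple}}\label{sec5}

In this section $g\ge5$, $k=3$, and $\CC$ is defined over an algebraically closed field $F\supset\C$. The {\sl number of moduli} of $(\CC,P_1,P_2,P_3)$ is the transcendence degree over $\C$ of the field generated by the cross-ratios of the branch points and the $x_i$. The number of moduli of $\CC$ is defined in the same way from the branch points alone. We bound these numbers and compare them with the dimension given by Lemma \ref{dense}.

\subsection*{Step 1}
We use the following consequence of Riemann's existence theorem. If the critical values of a nonconstant $\psi\in F(x)$ are defined over an algebraically closed field $F_1$ with $\C\subset F_1\subset F$, then $\psi\in F_1(x)$ after a change of the coordinate $x$.

\begin{lem}\label{relations}
If $P_1,P_2,P_3$ satisfy a relation, then $(\CC,P_1,P_2,P_3)$ has at most $g+2$ moduli. If they satisfy two linearly independent relations, then it has at most $4$ moduli.
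\end{lem}

\begin{proof}
Let $u$ be the function attached to a relation by Lemma \ref{units}. Suppose that $\tr u$ has degree $n$ and $s$ distinct poles. By \eqref{branch}, there are at most $n+g+1$ points where $\tr u=\pm2$. By the Hurwitz formula, the number of critical values other than $\pm2,\infty$ is at most
$$(2n-2)-(n-g-1)-(n-s)=g+s-1.$$
So, in a suitable coordinate, the branch points and the $s$ poles are defined over a field of transcendence degree at most $g+s-1$. The remaining $3-s$ points $x_i$ raise this to at most $g+2$.

Now let $u,v$ be attached to two independent relations. We have $(u,v)_{\iota Q}=(u,v)_Q$, and $(u,v)_Q=1$ unless $x(Q)$ is one of the $x_i$. So all these symbols lie in an algebraically closed field $F_0$ of transcendence degree at most $3$ over $\C$. Take $\psi$ from Proposition \ref{descent}. Let $\Sigma\subset\PP^1(F_0)$ be the set of poles of $\tr u$ and $\tr v$, viewed as functions of $\psi$. Then $\psi^{-1}(\Sigma)$ consists of $s\le3$ of the points $x_i$.

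The identity
$$(u-1/u)(v-1/v)=\tr(uv)-\tr(u/v)$$
shows that $F(u,v)$ is a quadratic extension of $F(\psi)$. On the corresponding double cover of the $\psi$-line, the divisors of $u$ and $v$ are linearly independent, have degree $0$, and are supported over $\Sigma$. Hence $\#(\Sigma)\ge2$. By the Hurwitz formula, $\psi$ has at most $s-2$ critical values outside $\Sigma$. By \eqref{branch}, $\psi$ maps the branch points into $\PP^1(F_0)$. So the number of moduli is at most $3+(s-2)+(3-s)=4$.
\end{proof}

\subsection*{Step 2}
The next lemma is proved by a tangent space computation of the kind used in \cite{CGT}, together with Pirola's argument.

\begin{lem}\label{endo}
If $J$ is simple and $\End(J)\ne\ZZ$, then $\CC$ has at most $g-1$ moduli.
\end{lem}

\begin{proof}
Suppose not. Then $\CC$ spreads out to a family of hyperelliptic curves $\CC_b$ with a Weierstrass section, over a smooth connected complex variety $B$ of dimension at least $g$. We may assume that the Kodaira--Spencer map is injective everywhere and that $\End(J)$ acts on the relative jacobian. The jacobian of a very general fiber is simple.

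For $b\in B$, identify $H=H^0(\CC_b,\Omega^1)$ with the space of binary forms of degree $g-1$. For nonzero subspaces $U,V\subset H$, let $UV$ be the span of all products. Comparing orders of vanishing at a point gives
\begin{equation}\label{product}
\dim UV\ge\dim U+\dim V-1.
\end{equation}
The space $HH$ has dimension $2g-1$ and is the cotangent space to the hyperelliptic deformations of $\CC_b$. So $T=T_bB$ is a subspace of $(HH)^*$, and any subspace of $HH$ killed by $T$ has dimension at most $g-1$.

Let $\nabla$ be the Gauss--Manin connection. For $\xi\in T$ and $\omega,\omega'\in H$, the number $\xi(\omega\omega')$ is, up to a fixed nonzero constant, the cup product of $\nabla_\xi\omega$ with $\omega'$. Endomorphisms commute with $\nabla$, and the Rosati involution $\dagger$ is adjunction for the cup product. Hence
\begin{equation}\label{rosati}
\xi(e\omega\cdot\omega')=\xi(\omega\cdot e^\dagger\omega')\quad\text{for } e\in\End(J)\otimes\QQ.
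\end{equation}

{\sl Case 1: there is $e\notin\QQ$ with $e^\dagger=e$.}
Then $\QQ(e)$ is a totally real field of degree $n\ge2$, and $H$ is the sum of $n$ eigenspaces of dimension $g/n$. Group them to get $H=H_1\oplus H_2$ with $2\le\dim H_2\le g/2$. By \eqref{rosati}, $T$ kills $H_1H_2$. By \eqref{product}, $\dim H_1H_2=g-1$, and $T$ is the full annihilator of $H_1H_2$.

If $p,q\in H_2$ were coprime, then $pH_1\cap qH_1=0$ because $q\notin H_1$, and we would get $\dim H_1H_2\ge g$. So the forms in $H_2$ have a common zero. Evaluation there is a nonzero vector of $T$ that kills $H_2H$.

This holds for every $b$. On some open ball in $B$, the vectors killing $H_2H$ form a nonzero holomorphic subbundle of the tangent bundle. Choose a point $b_0$ of the ball with simple jacobian, and a small disc $\Delta\ni b_0$ that is everywhere tangent to this subbundle. Let $s$ be a coordinate on $\Delta$. Along $\Delta$, the space $\nabla H_2$ is orthogonal to $H$, so it lies in $H$. Since $\nabla$ commutes with $e$, it lies in $H_2$. Thus over $\Delta$ there are linearly independent $\omega_1,\omega_2\in H_2$ with constant periods.

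Let $z_j$ be the integral of $\omega_j$ from the Weierstrass section. Then $dz_1,dz_2$ are single-valued holomorphic $1$-forms on the total space over $\Delta$, and $\iota$ changes their signs. Write $dz_1\wedge dz_2=\eta_s\wedge ds$. The differential $\eta_s$ on $\CC_s$ is holomorphic and $\iota$-invariant, hence zero. So, near a general point of $\CC_{b_0}$, we have $z_2=G(z_1)$ with $G$ independent of $s$. The rational functions
$$h_1=\omega_2/\omega_1=G'(z_1),\qquad h_2=dh_1/\omega_1=G''(z_1)$$
therefore map all nearby $\CC_s$ onto the same algebraic curve. Let $Y$ be its normalization. The forms $\omega_1=dh_1/h_2$ and $\omega_2=h_1\omega_1$ come from $Y$, so $Y$ has positive genus. The jacobian of $\CC_{b_0}$ is simple, so $Y$ has genus $g$. Then $\CC_s\cong Y$ for all nearby $s$, contrary to the injectivity of the Kodaira--Spencer map.

{\sl Case 2: every $e$ with $e^\dagger=e$ lies in $\QQ$.}
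Then there is $e\ne0$ with $e^\dagger=-e$, and $e^2\in\QQ^*$. Let $H=H_+\oplus H_-$ be the decomposition into eigenspaces of $e$. By \eqref{rosati}, $T$ kills $H_+H_++H_-H_-$. By \eqref{product}, both eigenspaces have dimension $p=g/2\ge3$, and $H_+H_+=H_-H_-$ has dimension $2p-1$.

A common zero of $H_+$ would be a common zero of $H_-$, hence of $H$, so there is none. Thus $H_+$ maps $\PP^1$ onto a nondegenerate curve in $\PP^{p-1}$ whose degree divides $g-1=2p-1$. This degree is not $p-1$, so it is at least $p$. A general hyperplane section $\omega=0$ then contains $p$ points in linearly general position in $\PP^{p-2}$. As $p\le2(p-2)+1$, they impose independent conditions on quadrics \cite[Ch.~III, \S\S1--2]{ACGH}. The $p$-dimensional space $\omega H_+$ vanishes at these points. Hence $\dim H_+H_+\ge2p$, a contradiction.
\end{proof}

\subsection*{Step 3}
Suppose that Theorem \ref{simple} is false. Then infinitely many points of $M_\tors$ have a simple jacobian. Let $Z$ be a component of dimension $d>0$ of their Zariski closure. Let $(\CC,P_1,P_2,P_3)$ be the geometric generic point of $Z_\C$; it has $d$ moduli.

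The jacobian $J$ is simple, since a proper nonzero abelian subvariety would specialize over a dense open subset of $Z$. So the abelian variety $A\subset J^3$ of Lemma \ref{dense} is isogenous to a power $J^m$, and $d=mg$. Since $d\le2g+2$, we have $m=1$ or $m=2$.

If $\End(J)=\ZZ$, then $P_1,P_2,P_3$ satisfy $3-m$ independent relations. Lemma \ref{relations} gives $2g\le g+2$ for $m=2$, and $g\le4$ for $m=1$. Both are false.

So $\End(J)\ne\ZZ$. Let $F_1$ be the algebraic closure of $\C(\lambda_1,\dots,\lambda_{2g-1})$. All endomorphisms of $J$ are defined over $F_1$. By Lemma \ref{endo}, $d\le(g-1)+3<2g$, so $m=1$ and $d=g$. After renumbering, the first projection $A\to J$ is an isogeny. Hence
$$NP_i=e_iP_1\qquad(i=2,3)$$
for some $N\ge1$ and $e_i\in\End(J)$. So $P_2$ and $P_3$ are algebraic over $F_1(P_1)$. Consequently $\CC$ has exactly $g-1$ moduli, and $P_1\notin\CC(F_1)$.

The group $G=\operatorname{Aut}(\CC)/\langle\iota\rangle$ has order at most $2$. Indeed, in a suitable coordinate $G\subset\mathrm{PGL}_2(\C)$, and the points with nontrivial stabilizer lie in $\PP^1(\C)$. Counting the free orbits of branch points gives $g-1\le(2g+2)/\#(G)$, which excludes $\#(G)\ge4$. If $\#(G)=3$, we may assume that $G$ acts by scalings and that $1$ is a branch point. This gives $g-1\le(2g+2)/3-1$, which is also false.

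Suppose that $e_i\ne0$, so that $e_i$ is an isogeny. The curve over $F_1$ with function field $F_1(P_1,P_i)$ has two nonconstant maps to $\CC$. Since $NP_i=e_iP_1$, they pull back $H^0(\CC,\Omega^1)$ to the same space. The function field of $\CC$ is generated by the functions $\omega'/\omega$ and $d(\omega'/\omega)/\omega$, where $\omega,\omega'$ are regular differentials; take $\omega=dx/y$ and $\omega'=x\omega$. Hence $F_1(P_1)=F_1(P_i)$, that is, $P_i=\tau_i(P_1)$ for some $\tau_i\in\operatorname{Aut}(\CC)$.

Since $x_1,x_2,x_3$ are distinct and $\#(G)\le2$, at most one of $e_2,e_3$ is nonzero. They are not both zero, by Lemma \ref{relations}. So we may assume that $P_3$ is torsion and that $\tau=\tau_2$ acts on $\PP^1$ as $x\mapsto-x$, in a suitable coordinate.

If this involution fixes $x_3$, then neither of its fixed points is a branch point, because the number of branch points is even. Then $\CC$ has an equation $y^2=f(x^2)$ and covers the curve $y^2=f(x)$ of genus $\lfloor g/2\rfloor$. This contradicts the simplicity of $J$.

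So $P_3$ and $\tau(P_3)$ are torsion points with distinct $x$-coordinates. They are defined over $F_1$, while $P_1$ is not. Thus $(\CC,P_1,P_3,\tau(P_3))$ has $g\ge5$ moduli and two independent relations. This contradicts Lemma \ref{relations} and proves Theorem \ref{simple}.

\section{Examples}\label{sec6}

\begin{proof}[Proof of Proposition \ref{sharp}]
We use a family of the type introduced by Flynn \cite{Flynn} and Lepr\'evost \cite{Lep}; the order $2g^2+2g+1$ already appears in \cite{Lep}. Let
$$\CC_t\colon\ y^2=(x-1)f_t(x),\qquad f_t(x)=x(x^g+t)^2-(x^g-t)^2.$$

We first compute the Galois group of $f_t$ over $\C(t)$. We have $f_t(w^2)=-G(w)G(-w)$, where $G(w)=w^{2g}(w+1)+t(w-1)$ is coprime to $G(-w)$. So squaring is a bijection from the solutions of
$$R(w):=w^{2g}\,\frac{1+w}{1-w}=t$$
to the roots of $f_t$. In particular, $f_t$ has $2g+1$ distinct roots, and $f_t(1)=4t\ne0$. The monodromy group of $R$ is transitive and contains a $2g$-cycle, so it is doubly transitive. The critical points of $R$ other than $0,\infty$ are simple. They are the roots of $gw^2-w-g$, which are real with product $-1$. Since $R(-1/w)=-1/R(w)$, their critical values are distinct. So the group contains a transposition and equals $S_{2g+1}$.

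A transposition changes some cross-ratio of the branch points. That cross-ratio is therefore a nonconstant algebraic function of $t$. Hence each isomorphism class occurs for only finitely many $t$, and $\CC_t$ is not defined over a number field when $t$ is transcendental.

By Zarhin's theorem \cite{Zarhin}, if a polynomial $f$ of degree $n\ge5$ over a field of characteristic zero has Galois group $S_n$, then the jacobian of $y^2=f(x)$ has geometric endomorphism ring $\ZZ$. We apply it after moving the branch point $1$ to infinity. It gives $\End(J)=\ZZ$ for transcendental $t$ and, by Hilbert's irreducibility theorem, for infinitely many $t\in\QQ$.

It remains to find four non-Weierstrass torsion points. Put $A_\pm=(x-1)(x^g\pm t)$. On $\CC_t$ we have
$$y^2-A_+^2=4tx^g(x-1),\qquad y^2-A_-^2=4tx^{g+1}(x-1).$$
Let $\OO=(1,0)$ and $P=(0,-t)$, and let $Q$ be the point at infinity where $y/x^{g+1}=-1$. Then
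\begin{align*}
\operatorname{div}(y-A_+)&=g(P)+(\OO)-(g+1)(Q),\\
\operatorname{div}(y-A_-)&=(g+1)(\iota P)+(\OO)-(g+1)(Q)-(\iota Q).
\end{align*}
So $gP=(g+1)Q$ and $-(g+1)P=gQ$ in $J$. Hence $P,\iota(P),Q,\iota(Q)$ are killed by $2g^2+2g+1$.
\end{proof}

For $g\ge5$, Theorems \ref{rigid} and \ref{height} show that $\CC_t$ has no other non-Weierstrass torsion points for transcendental $t$, and for all but finitely many rational $t$.

\begin{Rem}\label{genus5}
The tetrahedral group acts on the curves
$$y^2=x^3(x^3+8)^3-t(x^3-1)^3$$
of genus $5$, and it permutes the four roots of $x(x^3+8)$ transitively. The map $u=x^3$ to the genus $1$ curve $y^2=u(u+8)^3-t(u-1)^3$ is totally ramified over the two points with $u=0$. If the difference of these two points is torsion, then all eight points over the roots of $x(x^3+8)$ are torsion. The genus $1$ family is not isotrivial, since at $t=64$ the quartic becomes $(u^2-20u-8)^2$. A section of a non-isotrivial elliptic family takes torsion values infinitely often. So infinitely many curves of genus $5$ have at least $20$ torsion points.
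\end{Rem}

\end{document}
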